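\documentclass[12pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Knots in $S^1 \times S^2$ with Two Lens Space Surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the cyclic surgery theorem, a knot in $S^1 \times S^2$ has at most two lens space surgeries unless its exterior is Seifert fibered. We prove that exactly two knots attain this bound. It follows that the example of Bleiler, Hodgson and Weeks is the only hyperbolic knot in $S^1 \times S^2$ with cosmetic lens space surgeries. We also show that no further hyperbolic examples appear if $S^1 \times S^2$ is replaced by any manifold containing a non-separating sphere.
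\end{abstract}

\maketitle

\section{Introduction}

Two Dehn surgeries on a knot, along distinct slopes, are called \emph{cosmetic} if they yield homeomorphic manifolds. The pair is \emph{exotic} if no homeomorphism of the knot exterior carries one slope to the other. Such surgeries are the subject of \cite[Problem 1.81]{kir97}. The first exotic pair on a hyperbolic knot was found by Bleiler, Hodgson and Weeks \cite{bhw99}. Their knot lies in $S^1 \times S^2$, and its two surgeries are oppositely oriented copies of the lens space $L(49,18)$.

This knot is also extremal for the cyclic surgery theorem \cite{cgls87}. That theorem says that if $M$ is an irreducible knot exterior which is not Seifert fibered, then slopes whose fillings have cyclic fundamental group are at distance at most one from each other. There are therefore at most three such slopes, and for a knot in $S^1 \times S^2$ one of them is the meridian.

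\begin{question}
\label{q:main}
Which knots in $S^1 \times S^2$, other than those with Seifert fibered exterior, have two lens space surgeries? For which of them are the two surgeries cosmetic?
\end{question}

Throughout, homeomorphisms may reverse orientation, and we do not count $S^3$ or $S^1 \times S^2$ as a lens space. A knot in $S^1 \times S^2$ has \emph{order} $n \geq 0$ if it represents $n$ times a generator of $H_1(S^1 \times S^2)$.

Question~\ref{q:main} would reduce to a calculation if one knew the Berge conjecture for $S^1 \times S^2$, which predicts that every knot with a longitudinal lens space surgery is doubly primitive \cite{gre13, bbl16}. The conjecture is open, but the following are known:
\begin{itemize}
\item The lens spaces which arise, by work of Lisca and an observation of Rasmussen \cite{lis07, gre13}.
\item The doubly primitive knots, and the non-hyperbolic knots with lens space surgeries, by Baker, Buck and Lecuona \cite{bbl16}.
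\item The possible homology classes of the surgery duals, by Greene, Liang and Luecke \cite{gll26}.
\item The conjecture for knots of tunnel number one, by Li, Moriah and Pinsky \cite{lmp}.
\item The conjecture for knots of order at most five, by Baldwin and Sivek \cite{bs26}.
\end{itemize}
See also \cite{mat10} for cosmetic surgeries on non-hyperbolic knots in lens spaces, and \cite{bdh14} for manifolds with several lens space fillings obtained from the minimally twisted five-chain link.

Two knots are known to have the property in Question~\ref{q:main}. One is the Bleiler--Hodgson--Weeks knot, which has order seven and which we call $K_7$. The other, which we call $K_5$, has order five. Its exterior is the hyperbolic census manifold $m043$, and its lens space surgeries are $L(25,7)$ and $L(25,9)$; see \cite{bbl16} and \cite[Section 1]{bs26}. We show that there are no others.

\begin{thm}
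\label{thm:main}
Let $K \subset S^1 \times S^2$ be a knot whose exterior is not Seifert fibered. If two distinct surgeries on $K$ yield lens spaces, then a homeomorphism of $S^1 \times S^2$ carries $K$ to $K_5$ or to $K_7$.
\end{thm}

\begin{cor}
Up to homeomorphism, $K_7$ is the only hyperbolic knot in $S^1 \times S^2$ with a cosmetic pair of lens space surgeries.
\end{cor}

\begin{proof}
By the cyclic surgery theorem $K_5$ has only two lens space surgeries, and $L(25,7)$ is not homeomorphic to $L(25,9)$.
\end{proof}

For hyperbolic knots the ambient manifold need not be prime. We write $M(\gamma)$ for the Dehn filling of $M$ along a slope $\gamma$.

\begin{thm}
\label{thm:sum}
Let $M$ be an orientable one-cusped hyperbolic three-manifold with two lens space fillings. If some filling of $M$ contains a non-separating sphere, then $M$ is the exterior of $K_5$ or of $K_7$.
\end{thm}

Theorem~\ref{thm:main} is proved in two steps. First, Reidemeister torsion turns a pair of lens space surgeries on a knot of order $n$ into an equation among the diagonals of a regular $n$-gon, and only the pentagon and the heptagon satisfy it. Second, we identify the knot. Order seven is outside the range of \cite{bs26}, and the Seifert surface is too large for Baker's theorem on knots of small genus \cite{bak06}, so we prove the following case of the Berge conjecture for $S^1 \times S^2$. It places no bound on the order. A \emph{core} of a lens space is the core of one of its two Heegaard solid tori, and simple knots are defined in Section~\ref{sec:top}.

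\begin{thm}
\label{thm:simple}
Let $J$ be a knot in a lens space $Y$ whose exterior is not Seifert fibered, and suppose $J$ is surgery dual to a knot of order $n$ in $S^1 \times S^2$. If the linking number of $J$ with each core of $Y$ is $\pm 1/n$ or $\pm 2/n$ in $\Q/\Z$, then $J$ is simple.
\end{thm}

\subsection{Discussion}

Our results answer Question~\ref{q:main} completely, but they do not classify all cosmetic surgeries between lens spaces. Suppose a hyperbolic manifold $M$ has lens space fillings $M(\alpha)$ and $M(\beta)$ of the same order. Then $\alpha$, $\beta$ and the rational longitude $\lambda$ are pairwise at distance one, just as above. Both of our steps, however, use a non-separating sphere in $M(\lambda)$, and we do not know what happens without one.

\begin{question}
Is the exterior of $K_7$ the only hyperbolic manifold with an exotic pair of lens space fillings?
\end{question}

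\subsection{Outline}

Section~\ref{sec:top} fixes notation and contains our lemmas on torsion and on intersections of surfaces. Section~\ref{sec:proof} proves Theorems~\ref{thm:simple} and~\ref{thm:main}, and Section~\ref{sec:sum} proves Theorem~\ref{thm:sum}.

\section{Topological Set-Up}
\label{sec:top}

A knot $J$ in a lens space $Y$ is \emph{one-bridge} if it can be isotoped to meet each Heegaard solid torus in a single boundary parallel arc. It is \emph{simple} if the two arcs can be taken to lie in meridian disks whose boundaries intersect minimally. Each non-zero class in $H_1(Y)$ contains a unique simple knot. The knot $J$ is \emph{Floer simple} if $\widehat{HFK}(Y,J)$ has rank $|H_1(Y)|$.

\begin{thm}[{\cite[Proposition 3.3]{hed11}}]
\label{thm:hedden}
A one-bridge, Floer simple knot in a lens space is simple.
\end{thm}

For the rest of this section, $J$ is a knot in a lens space $Y$, and $M = Y - \nu(J)$ is its exterior, where $\nu$ denotes an open regular neighborhood. We assume that $M$ is irreducible and not Seifert fibered, and that
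$$
M(\lambda) = (S^1 \times S^2) \# N
$$
for some slope $\lambda$. Since $b_1(M) = 1$, the number $k = |H_1(N)|$ is finite. The following facts are contained in \cite[Theorems 1.1 and 1.9, Corollary 1.10]{gll26}. The fibration in (iv) is due to Cebanu and to Ni and Vafaee \cite[Theorem 1.1]{nv19}.

\begin{thm}
\label{thm:facts}
Under these assumptions:
\begin{enumerate}[label=(\roman*)]
\item $M$ contains a properly embedded, connected, oriented planar surface $F$, whose boundary consists of $n \geq 2$ coherently oriented curves of slope $\lambda$.
\item The slope $\lambda$ is at distance one from the meridian of $J$, and $|H_1(Y)| = kn^2$.
\item $J$ is Floer simple.
\item If $k = 1$, then $N = S^3$ and $F$ is a fiber of a fibration $M \to S^1$.
\end{enumerate}
\end{thm}

Intersection with $F$ defines a surjection $\phi : H_1(M) \to \Z$. It sends $\lambda$ to $0$ and the meridian of $J$ to $\pm n$, so it descends to a surjection $H_1(Y) \to \Z/n$. This second map is $n$ times the linking number with $J$. In particular $J$ is homologically non-trivial, and does not lie in a ball.

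Each core generates $H_1(Y)$, so the two cores are sent to units $\pm a$ and $\pm b$ of $\Z/n$. We normalize so that $1 \leq a \leq b \leq n/2$, and call $(a,b)$ the \emph{type} of $J$. Let
$$
[a] = \frac{\sin(a\pi/n)}{\sin(\pi/n)},
$$
the length of a diagonal spanning $a$ sides of a regular $n$-gon with unit side. Note that $[1] = 1$, and that $[a]$ is strictly increasing for $1 \leq a \leq n/2$.

Our first lemma is a surgery formula for Reidemeister torsion, in the spirit of those of Milnor and Turaev. We refer to \cite{tur01} for background.

\begin{lemma}
\label{lem:torsion}
Let $\alpha$ and $\beta$ be distinct lens space slopes of $M$, and suppose the dual knots in $M(\alpha)$ and $M(\beta)$ have types $(a,b)$ and $(a',b')$. Then
\begin{equation}
\label{eq:polygon}
\frac{1}{[a][b]} + \frac{1}{[a'][b']} = k.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta = e^{2\pi i/n}$, and let $\rho$ be the character $x \mapsto \zeta^{\phi(x)}$ of $H_1(M)$. It is non-trivial, but it is trivial on $\partial M$, so it extends over every filling $M(\gamma)$. Let $\tau(\gamma) \geq 0$ be the absolute value of the Reidemeister torsion of $M(\gamma)$ with coefficients in $\C_\rho$, taken to be zero if the twisted complex is not acyclic.

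We compute $\tau(\gamma)$ from a Heegaard diagram. Build $M$ from a genus $g$ handlebody by attaching $g-1$ two-handles. Then $M(\gamma)$ is obtained by attaching a $g$th two-handle along $\gamma$, followed by a three-handle. Let $x_1, \dots, x_g$ be the loops given by the one-handles, and $y_1, \dots, y_g$ the loops dual to the two-handles. The twisted chain complex is
$$
\C \xrightarrow{\partial_3} \C^g \xrightarrow{\partial_2} \C^g \xrightarrow{\partial_1} \C,
$$
where, up to signs and powers of $\zeta$, the entries of $\partial_1$ are $\rho(x_i) - 1$ and those of $\partial_3$ are $\rho(y_j) - 1$. Let $A_\gamma$ be the matrix whose rows are the boundaries of the two-handles. If $\rho(x_i) \neq 1$ and $\rho(y_j) \neq 1$, then
\begin{equation}
\label{eq:minor}
\tau(\gamma) = \frac{|\det A'_\gamma|}{|\rho(x_i) - 1|\,|\rho(y_j) - 1|},
\end{equation}
where $A'_\gamma$ is $A_\gamma$ with column $i$ and row $j$ deleted.

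The loop $y_g$ is the core of the filling solid torus, so $\rho(y_g) = 1$. For $j < g$, the loop $y_j$ is the cocore of a two-handle of $M$ closed up by a path in $\partial M$, so $\rho(y_j)$ does not depend on $\gamma$. We can therefore use the same $i$, and the same $j < g$, for every $\gamma$. The equation $\partial_2\partial_3 = 0$ expresses row $j$ as a combination of the other rows of index less than $g$. It follows that $\det A'_\gamma$, viewed as a linear function of its last row, vanishes on the boundaries of all two-handles of $M$. It thus induces a linear functional on $H_1(M;\C_\rho)$. Composing with the map
$$
\iota : H_1(\partial M; \C) \to H_1(M; \C_\rho)
$$
induced by inclusion, and dividing by the denominator in (\ref{eq:minor}), we obtain a linear functional $\Phi$ on $H_1(\partial M;\C)$ with $|\Phi(\gamma)| = \tau(\gamma)$ for every slope $\gamma$.

Since $\rho$ is unitary, Poincar\'e--Lefschetz duality shows that $\ker \iota$ is its own annihilator under the sesquilinear intersection form on $H_1(\partial M;\C)$. It is therefore spanned by a vector $v \neq 0$ with $v \cdot \bar{v} = 0$. Such a vector is a complex multiple of a real one. So $\Phi$ vanishes on a line in $H_1(\partial M;\R)$, and maps this real plane into a real line in $\C$.

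By the cyclic surgery theorem and Theorem~\ref{thm:facts}(ii), the slopes $\alpha$, $\beta$ and $\lambda$ are pairwise at distance one. Hence $\lambda = \pm\alpha \pm \beta$, and by the previous paragraph
\begin{equation}
\label{eq:triad}
\tau(\lambda) = |\tau(\alpha) \pm \tau(\beta)|.
\end{equation}

Formula (\ref{eq:minor}) holds for any Heegaard diagram. Genus one diagrams give
$$
\tau(\alpha) = \frac{1}{|\zeta^a - 1|\,|\zeta^b - 1|}, \qquad \tau(\beta) = \frac{1}{|\zeta^{a'} - 1|\,|\zeta^{b'} - 1|}.
$$
For $M(\lambda)$, take the connected sum of a genus one diagram of $S^1 \times S^2$ with a diagram of $N$, and delete the row and column of the first summand. The map $\phi$ extends over $M(\lambda)$ and vanishes on $H_1(N)$, so what remains is a presentation matrix for $H_1(N)$. Thus $\tau(\lambda) = k/|\zeta - 1|^2$. Multiplying (\ref{eq:triad}) by $|\zeta - 1|^2$ gives
$$
k = \left| \frac{1}{[a][b]} \pm \frac{1}{[a'][b']} \right|.
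$$
Both fractions lie in $(0,1]$ and $k \geq 1$, so the sign is positive.
\end{proof}

We turn to intersections of surfaces. Let $Z$ be either $Y$ or a solid torus in $Y$ containing $J$ in its interior. Call a properly embedded, oriented surface $S \subset Z - \nu(J)$ \emph{coherent of degree $m$} if:
\begin{itemize}
\item every component of $S$ meets $\partial \nu(J)$;
\item on each boundary torus, $\partial S$ consists of coherently oriented essential curves;
\item $\partial S$ meets each meridian of $J$ in $m \geq 1$ points, all of the same sign.
\end{itemize}
For example, $F$ is coherent of degree $n$, and $\chi(F) = 2 - n > -n$.

Let $P \subset Z$ be a properly embedded, oriented surface transverse to $J$ and to $S$. The points of $J \cap P$ cut $J$ into \emph{segments}. The arcs of $S \cap P$ are \emph{edges}, and an edge \emph{ends at} $x \in J \cap P$ if it has an endpoint on the meridian around $x$. The components of $S$ cut along $P$ are \emph{faces}, and the arcs in which a face meets $\partial\nu(J)$ are its \emph{corners}. Each segment carries $m$ corners. A \emph{Scharlemann disk of length $\ell \geq 1$} is a disk face, disjoint from $\partial Z$, whose $\ell$ corners all run along the same segment.

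The two endpoints of an edge are intersection points of $\partial S$ and $\partial(P - \nu(J))$ with opposite signs. So an edge can only join two points of $J \cap P$ if they have opposite signs. This is the usual \emph{parity rule}.

The next lemma is a version of a standard existence result for Scharlemann cycles; see \cite[Section 2.6]{cgls87} and \cite{hm97}. We include a short counting proof, reminiscent of the ordering argument of Duncan and Howie \cite{dh91}.

\begin{lemma}
\label{lem:sch}
Let $S$ be coherent of degree $m$, with $\chi(S) > -m$, and assume no circle of $S \cap P$ bounds a disk in $S$. Suppose there is a point $x \in J \cap P$ which is not joined to $\partial Z$ by an edge. Then there is a Scharlemann disk.
\end{lemma}

\begin{proof}
By the parity rule, $m$ distinct edges end at $x$. Cutting $S$ along them gives a surface of positive Euler characteristic, which has a disk component $\Delta$. This disk is disjoint from $\partial Z$. If there are $e$ edges in its interior, then it is a union of $e+1$ faces, all of them disks.

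Orient $J$ in the direction of $\partial S$, and list the points of $J \cap P$ in order as $x = x_0, x_1, \dots, x_t = x$. Give the number $i$ to the segment from $x_{i-1}$ to $x_i$, and to the corners along it. The oriented boundary of a face passes along edges from each corner to the next. Call such a passage an \emph{ascent} if the number strictly increases.

An edge interior to $\Delta$ joins points $x_i$ and $x_j$ with $0 < i < j < t$. Its two sides give passages $i \to j+1$ and $j \to i+1$, and exactly one of these is an ascent. An edge joining $x$ to $x_j$ gives passages $t \to j+1$ and $j \to 1$, and neither is an ascent. So the $e+1$ faces in $\Delta$ have only $e$ ascents among them. A face with no ascent is a Scharlemann disk.
\end{proof}

\begin{rmk}
\label{rmk:lens}
Let $f$ be a Scharlemann disk of length $\ell$ along a segment $\kappa$. If $\ell = 1$, then $f$ guides an isotopy of $\kappa$ into $P$. If $\ell \geq 2$ and $P$ is a sphere or a disk, then a regular neighborhood of $P \cup \kappa \cup f$ is a punctured lens space of order $\ell$. This cannot happen if $Z$ is a solid torus. It also cannot happen if $Z = Y$ and $S = F$, since $Y$ is prime and $\ell \leq n < |H_1(Y)|$.
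\end{rmk}

\begin{cor}
\label{cor:local}
No ball in $Y$ meets $J$ in a single knotted arc.
\end{cor}

\begin{proof}
Let $P$ be the boundary of such a ball. The annulus $P \cap M$ is incompressible and $M$ is irreducible, so we can remove by an isotopy any circles of $F \cap P$ which bound disks in $F$. By Lemma~\ref{lem:sch} and Remark~\ref{rmk:lens}, one of the two segments of $J$ is parallel into $P$. It is not the knotted one, so $J$ can be isotoped into the ball, a contradiction.
\end{proof}

The next two lemmas use a Scharlemann disk to find a core of $Y$ which meets $F$ as few times as homology allows.

\begin{lemma}
\label{lem:chord}
Let $\kappa$ be a properly embedded arc in a solid torus $V$, let $H = V - \nu(\kappa)$, and let $\mu \subset \partial H$ be a meridian of $\kappa$. Suppose $f \subset H$ is a properly embedded disk whose boundary crosses $\mu$ exactly $\ell \geq 2$ times, always in the same direction. Then some arc in $f$ and some arc in $\mu$, with common endpoints in $\partial f \cap \mu$, together form a knot isotopic to the core of $V$.
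\end{lemma}

\begin{proof}
We first show that $H$ is a handlebody. The curve $\partial f$ is non-separating in $\partial H$, so cutting $H$ along $f$ gives a manifold $V' \subset V$ with torus boundary. We recover $V$ from $V'$ by attaching a one-handle, and then a two-handle which runs over it $\ell$ times in the same direction. Hence $H_1(V,V') \cong \Z/\ell$, and the map $H_1(V') \to H_1(V)$ is non-zero. A submanifold of a solid torus bounded by a single torus either is a solid torus or lies in a ball, so $V'$ is a solid torus and $H$ is a handlebody.

Attaching a two-handle to $H$ along $\mu$ gives the handlebody $V$. By \cite{gor87}, this implies that $\mu$ is primitive: there is a properly embedded disk $E \subset H$ whose boundary crosses $\mu$ once. We may assume that $E \cap f$ consists of arcs disjoint from $\mu$, and we induct on their number.

Suppose $E \cap f = \varnothing$. Cutting $H$ along $E$ gives a solid torus $V_0$ with the same core as $V$, and $\mu$ becomes an arc in $\partial V_0$. This arc crosses $\partial f$ twice in succession in the same direction, so $\partial f$ does not separate $\partial V_0$, and $f$ is a meridian disk of $V_0$. The part of $\mu$ between two successive crossings spans the annulus $\partial V_0 - \partial f$. Closing it up with an arc in $f$ gives a core.

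Now suppose $E \cap f \neq \varnothing$. The arcs cut at least two outermost disks from $E$, so one of these, $E_0$, misses $\mu$. Its arc divides $f$ into two disks $f_1$ and $f_2$. After a small isotopy near $E_0$, each disk $f_i \cup E_0$ meets $E$ in fewer arcs than $f$ does, and meets $\mu$ exactly in $f_i \cap \mu$. If one of them meets $\mu$ at least twice, we apply the inductive hypothesis to it. The resulting arc can be isotoped into $f_i$ with its endpoints fixed, and we are done. Otherwise $\ell = 2$, and $f_1 \cup E_0$ meets $\mu$ once. This disk can be pushed off $f$, and using it in place of $E$ returns us to the previous case.
\end{proof}

\begin{lemma}
\label{lem:core}
Suppose $J$ has type $(a,b)$. Then there is a knot $z$ in the interior of $M$, isotopic in $Y$ to a core, which meets $F$ in exactly $a$ or exactly $b$ points, all of the same sign. If $F$ is a fiber, then $z$ can be taken transverse to the fibration.
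\end{lemma}

\begin{proof}
We use Gabai's thin position lemma \cite[Section 4]{gab87}, extended to Heegaard surfaces by Rieck \cite{rie00} and applied in the present setting by Baker \cite{bak06}. It states that either $J$ is isotopic into a Heegaard torus, or there is a Heegaard torus $T$, meeting $J$ and transverse to $J$ and $F$, such that no arc of $F \cap T$ is boundary parallel in $F$. The first alternative would make $M$ reducible or Seifert fibered, so the second holds.

If a circle of $F \cap T$ bounds a disk in $F$, surger $T$ along an innermost such disk. Repeat until there are none. This does not affect the arcs of intersection. The result is a union of spheres and at most one torus, and the torus, if present, is isotopic to $T$ in $Y$. Let $P$ be a component which meets $J$. Lemma~\ref{lem:sch} provides a Scharlemann disk $f \subset F$ for $P$, and its length is at least two because no edge is boundary parallel in $F$. By Remark~\ref{rmk:lens}, $P$ is not a sphere, so it is a Heegaard torus.

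Apply Lemma~\ref{lem:chord} to $f$, its segment, and the solid torus containing them. We obtain a meridian $\mu$ of $J$ and an arc $c \subset F$ with endpoints on $\mu$, such that $c$ together with an arc of $\mu$ forms a core of $Y$. The two arcs of $\mu$ with these endpoints are isotopic across a meridian disk of $J$, so either may be used. The points of $\partial F$ divide $\mu$ into $n$ intervals, and we use an arc made of $j \leq n/2$ of them.

This arc leaves $F$ on one side, crosses it $j-1$ times in the same direction, and returns from the other side. We can therefore push the loop into the interior of $M$, and tilt $c$, to get a knot $z$ which meets $F$ in exactly $j$ points of the same sign. If $F$ is a fiber, we may take $\mu$ transverse to the fibration, and tilting $c$ then makes all of $z$ transverse. Finally $\phi(z) = \pm j$ and $1 \leq j \leq n/2$, so $j$ equals $a$ or $b$.
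\end{proof}

Our last lemma adapts an argument of Gabai \cite{gab89}, who treated knots in a solid torus with a solid torus surgery. We need to allow surfaces of any genus, with boundary slope on $J$ that need not be longitudinal.

\begin{lemma}
\label{lem:bridge}
Suppose $J$ lies in a Heegaard solid torus $U \subset Y$, and $U - \nu(J)$ contains a coherent surface $S$ of degree $m$ with $\chi(S) > -m$. Then $J$ is one-bridge.
\end{lemma}

\begin{proof}
Choose a meridian disk $D$ of $U$ which minimizes $w = |J \cap D|$. We have $w \geq 1$, since $J$ does not lie in a ball. We may assume that $\partial D$ meets $\partial S$ minimally and, after disk swaps, that no circle of $S \cap D$ bounds a disk in $S$.

By Remark~\ref{rmk:lens} and the minimality of $w$ there are no Scharlemann disks. So, by Lemma~\ref{lem:sch}, every point of $J \cap D$ is joined to $\partial D$ by an edge. The points of $\partial S \cap \partial D$ all have the same sign, and it follows that the points of $J \cap D$ all have the same sign too. Hence every edge runs from a point of $J \cap D$ to $\partial D$. There are $mw$ edges, and they form $w$ disjoint stars in $D$.

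Let $c(f)$ be the number of corners of a face $f$. There are $mw$ corners in all, so
$$
\sum_f \big(c(f) - \chi(f)\big) = mw - \big(\chi(S) + mw\big) < m.
$$
Call $f$ a \emph{rectangle} if it is a disk with one corner. Its sides are then a corner, two edges, and an arc in $\partial U$. Rectangles contribute zero to the sum, and every other face contributes at least $c(f)/2$. Therefore fewer than $2m$ corners lie outside the rectangles.

Let $x \in J \cap D$ be the center of an outermost star, so that all the other stars lie in a single sector of $D$ cut off by the edges at $x$. Starting from each of the $m$ points of $\partial S$ on the meridian around $x$, follow $\partial S$ once around $J$. These $m$ paths partition the corners, so one of them contains at most one corner outside the rectangles. Fix such a path. Let $\kappa$ be the segment carrying the exceptional corner, or any segment if there is none.

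The rectangles at the other $w-1$ corners of the path form two strips, one from $x$ to the start of $\kappa$ and one from the end of $\kappa$ back to $x$. Either may be empty. If both are non-empty, their end edges at $x$ either coincide or cobound a sector of $D$ which misses the other stars, and we join the strips along this edge or sector. In every case we obtain an isotopy of $J - \kappa$ to an arc in $\partial U$. It carries $\kappa$ to an arc $\kappa'$, properly embedded in the ball $U - \nu(D)$, with endpoints on $\partial U$. By Corollary~\ref{cor:local}, $\kappa'$ is unknotted in this ball, so it is boundary parallel in $U$. Pushing the other arc into the complementary solid torus puts $J$ in one-bridge position.
\end{proof}

\section{Proofs of Theorems \ref{thm:simple} and \ref{thm:main}}
\label{sec:proof}

A knot $K \subset S^1 \times S^2$ with a lens space surgery has non-zero order. Any sphere in its exterior $M$ therefore separates $S^1 \times S^2$ and bounds a ball which misses $K$, so $M$ is irreducible. If $M$ is not Seifert fibered, then Section~\ref{sec:top} applies to the dual knot, with $k = 1$ and with $n$ equal to the order of $K$.

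\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By hypothesis $J$ has type $(a,b)$ with $b \leq 2$. By Theorems~\ref{thm:hedden} and~\ref{thm:facts}(iii), it is enough to show that $J$ is one-bridge. Let $z$ be the knot given by Lemma~\ref{lem:core}, transverse to the fibration of $M$. Then $U = Y - \nu(z)$ is a Heegaard solid torus containing $J$. The manifold $X = U - \nu(J)$ fibers over the circle, and its fiber $F_0 = F \cap X$ is coherent of degree $n$.

If $z$ meets $F$ once, then $\chi(F_0) = 1 - n$ and Lemma~\ref{lem:bridge} applies. So suppose $z$ meets $F$ twice. Then $\chi(F_0) = -n$, which just misses the hypothesis of that lemma. We will do better with a nearby fibration.

Let $D$ be a meridian disk of $U$, let $D_0 = D \cap X$, and let $\omega$ be the algebraic intersection number of $J$ with $D$. The total intersection number of $\partial F_0$ with $\partial D_0$ on $\partial X$ is zero. The torus $\partial\nu(J)$ contributes $\pm n\omega$. On $\partial U$ the curve $\partial F_0$ consists of two meridians of $z$, so this torus contributes $\pm 2|H_1(Y)| = \pm 2n^2$. Hence $\omega = \pm 2n$, which is even.

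By Thurston \cite{thu86}, $[F_0]$ lies in an open cone in $H_2(X,\partial X;\R)$ in which every integral class is represented by a union of fibers of a fibration, with Euler characteristic depending linearly on the class. For a large even integer $r$, let $S_+$ and $S_-$ be such representatives of $r[F_0] + [D_0]$ and $r[F_0] - [D_0]$. Both are coherent of degree $rn$, because $D_0$ meets $\partial\nu(J)$ in meridians. By linearity,
$$
\chi(S_+) + \chi(S_-) = 2r\chi(F_0) = -2rn.
$$
Modulo two, the class of $\partial S_+$ equals that of $\partial D_0$. This is non-zero on $\partial U$, and zero on $\partial \nu(J)$ since $\omega$ is even. So $S_+$ has an odd number of boundary components on the first torus and an even number on the second, and $\chi(S_+)$ is odd. Since $rn$ is even, $\chi(S_+) \neq -rn$. Thus one of $S_+$ and $S_-$ has Euler characteristic greater than $-rn$, and Lemma~\ref{lem:bridge} shows that $J$ is one-bridge.
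\end{proof}

We now prove Theorem~\ref{thm:main}. Let $K$ have order $n$ and exterior $M$, and let $\alpha$ and $\beta$ be distinct lens space slopes. Let $(a,b)$ and $(a',b')$ be the types of the two dual knots, labeled so that $[a][b] \leq [a'][b']$. Write $Y = M(\alpha)$, and let $J \subset Y$ be the dual knot.

\begin{claim}
\label{clm:one}
We have $(a,b) = (1,2)$, and $n$ is $5$ or $7$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:one}]
Equation (\ref{eq:polygon}) holds with $k = 1$, so
$$
1 < [a][b] \leq 2.
$$
Let $u = 2\cos(\pi/n)$, so that $[2] = u$ and $[3] = u^2 - 1$. The entries of a type are coprime to $n$ and at most $n/2$. An entry equal to $2$ therefore forces $n$ to be odd and at least $5$, and an entry greater than $2$ forces $n \geq 7$.

Consider any type $(c,d)$ other than $(1,1)$ and $(1,2)$. If it is $(2,2)$, then $[c][d] = u^2 > 2$. Otherwise $d \geq 3$ and $[c][d] \geq u^2 - 1 > 2$, since $n \geq 7$. In both cases
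\begin{equation}
\label{eq:bound}
[c][d] > 2 \quad \text{and} \quad [c][d] \geq u^2 - 1.
\end{equation}
It follows that $(a,b) = (1,2)$, and that $n$ is odd and at least $5$.

Now (\ref{eq:polygon}) gives $[a'][b'] = u/(u-1)$. This exceeds $2$ because $1 < u < 2$, so $(a',b')$ is neither $(1,1)$ nor $(1,2)$. By (\ref{eq:bound}),
$$
\frac{u}{u-1} \geq u^2 - 1.
$$
If $n \geq 9$ then $u > 1.85$, so the left side is less than $2.2$ and the right side is greater than $2.4$. Hence $n$ is $5$ or $7$.
\end{proof}

\begin{rmk}
The two surviving cases of (\ref{eq:polygon}) are classical. For $n = 5$ the number $u$ is the golden ratio, $(a',b') = (2,2)$, and the equation reads $u^{-1} + u^{-2} = 1$. For $n = 7$ we have $(a',b') = (1,3)$, and the equation is the heptagon identity
$$
\frac{1}{\sin(2\pi/7)} + \frac{1}{\sin(3\pi/7)} = \frac{1}{\sin(\pi/7)}.
$$
\end{rmk}

\begin{claim}
\label{clm:two}
If $n = 5$ then $Y \cong L(25,7)$, and if $n = 7$ then $Y \cong L(49,18)$.
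\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:two}]
We use Lisca's theorem \cite{lis07}, in the form stated in \cite[Theorem 1.3]{gll26}. A lens space with a longitudinal surgery to $S^1 \times S^2$ is homeomorphic to $L(q^2,s)$, where for some integers $d$ and $q$ either
\begin{enumerate}[label=(\roman*)]
\item $s = dq + 1$ and $\gcd(d,q) \in \{1,2\}$, or
\item $s = d(q-1)$, where $d$ is odd and divides $q-1$ or $2q+1$.
\end{enumerate}
Here $q = \pm n$. The class of one core of $L(q^2,s)$ is $\pm s$ times the class of the other. Since $J$ has type $(1,2)$, it follows that $s \not\equiv \pm 1$ modulo $n$. This excludes (i), and in (ii) it requires $d \not\equiv \pm 1$ modulo $n$. The possibilities are:
$$
\begin{array}{r|l|l}
q & |d| \text{ allowed by (ii)} & |s| \text{ when } d \not\equiv \pm 1 \\ \hline
5 & 1, 11 & \text{none} \\
-5 & 1, 3, 9 & 18 \\
7 & 1, 3, 5, 15 & 18, 30 \\
-7 & 1, 13 & \text{none}
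\end{array}
$$
The claim follows, since $18 \equiv -7$ modulo $25$ and $18 \cdot 30 \equiv 1$ modulo $49$.
\end{proof}

\begin{claim}
\label{clm:three}
The pair $(Y,J)$ is determined up to homeomorphism by $n$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:three}]
By Claim~\ref{clm:one} and Theorem~\ref{thm:simple}, $J$ is simple, so it is determined by its homology class. The linking form of $Y$ is non-degenerate, so this class is determined by the value of $\phi$ on a core, modulo $n$. Changing the sign of that value only reverses the orientation of $J$.

Suppose $n = 7$, and label and orient the cores so that $[c_2] = 18[c_1]$ in $H_1(Y)$. If $\phi(c_1)$ is $\pm 1$, $\pm 2$ or $\pm 3$ modulo $7$, then $\phi(c_2)$ is $\pm 3$, $\pm 1$ or $\pm 2$ respectively. Only the second choice has type $(1,2)$.

Suppose $n = 5$. Then $\phi$ is $\pm 1$ on one of the two cores, and $J$ is determined by which one. Since $7^2 \equiv -1$ modulo $25$, there is a homeomorphism of $L(25,7)$ which exchanges the cores. It exchanges the two possibilities for $J$.
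\end{proof}

By Claim~\ref{clm:three} the exterior $M$ is determined by $n$. The meridian of $K$ is the rational longitude of $M$, so the pair $(S^1 \times S^2, K)$ is determined by $n$ as well. Up to homeomorphism, then, at most one knot of order five and one of order seven satisfy the hypotheses of Theorem~\ref{thm:main}, and by Claim~\ref{clm:one} no knot of any other order does. Since $K_5$ and $K_7$ satisfy these hypotheses, $K$ is one of them. \qed

\section{Knots in Non-Prime Manifolds}
\label{sec:sum}

Equation (\ref{eq:polygon}) leaves little room for a second summand, and the one remaining case is not hyperbolic.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
We regard $M$ as a compact manifold with torus boundary. It is irreducible and not Seifert fibered, and a filling containing a non-separating sphere has the form $M(\lambda) = (S^1 \times S^2) \# N$. So Section~\ref{sec:top} applies to the dual knot $J$ in either lens space filling $Y$. If $k = 1$, then $N = S^3$ by Theorem~\ref{thm:facts}(iv), and the result follows from Theorem~\ref{thm:main}.

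Suppose $k \geq 2$. Each term on the left side of (\ref{eq:polygon}) is at most one, so $k = 2$ and $J$ has type $(1,1)$. Lemma~\ref{lem:core} gives a knot $z \subset M$, isotopic in $Y$ to a core, which meets $F$ once. Cap off $F$ to a sphere $\widehat{F} \subset M(\lambda)$. A regular neighborhood of $\widehat{F} \cup z$ is a punctured copy of $S^1 \times S^2$ in which $z$ is $S^1 \times \{\mathrm{pt}\}$, so
$$
M(\lambda) - \nu(z) \cong (S^1 \times D^2) \# N.
$$
This manifold is reducible, and it is obtained from the solid torus $Y - \nu(z)$ by surgery on $J$. Scharlemann proved that a knot in a solid torus which does not lie in a ball, and which has a reducible surgery, is a cable knot \cite{sch90}. Hence $J$ is a cable knot, which contradicts the hyperbolicity of $M$.
\end{proof}

\end{document}
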